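\documentclass[11pt,onecolumn,prb]{revtex4-2}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Which simple spin models can have non-concave entropies?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spin-$\frac12$ models with pair interactions are studied to determine which shapes their microcanonical entropy can take. If the couplings are non-negative and a single field is allowed to be negative, then every function that can be the entropy of a spin-$\frac12$ system occurs. If no coupling or field is negative, then the entropy is strictly concave from the ground state up to its first global maximum, whatever the range, strength and geometry of the interactions. The second result follows from a H\"older bound on the energy as a function of the temperature, which is uniform over all Ising ferromagnets and excludes a latent heat at every finite positive temperature.
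\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find out how far, and under what conditions, the entropy of a simple spin model can depart from concavity. By a simple model we mean $N$ spins $\sigma_i=\pm1$ with energy
\begin{equation}
U=-\sum_{i<j}J_{ij}\sigma_i\sigma_j-\sum_i H_i\sigma_i+\text{const},
\label{eqU}
\end{equation}
the constant being chosen so that $\min U=0$. The parameters may depend on $N$ in any way. We call the model a \emph{ferromagnet} if all the $J_{ij}$ and $H_i$ are non-negative. For a ferromagnet we also allow $J_{ij}=\infty$, which imposes $\sigma_i=\sigma_j$.

Touchette~\cite{touchette2008} gave two such models with non-concave entropies, both built from a block of frozen spins. After reversing all spins, both are ferromagnets. Their entropies have two maxima of equal height, and their first-order transition lies at inverse temperature $\beta=0$. Non-concavity at finite temperature is known for spin-1 and Potts models~\cite{barre2001,barre2007} and for Ising models with competing interactions~\cite{mukamel2005}. Entropies with affine pieces are also known~\cite{fronczak2019}, and the generic singularities have been classified~\cite{bouchet2005}. Reference~\cite{campa2009} reviews the subject. These works trace non-concavity to long-range interactions, but they do not say which long-range interactions can produce it.

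We show that the signs in Eq.~\eqref{eqU} are decisive. With one negative field, \emph{every} conceivable entropy is realized (Theorem~\ref{thmall}). With none, the energy per spin is a H\"older continuous function of $\beta>0$, with constants that do not depend on the model or on $N$ (Theorem~\ref{thmholder}, our main result). The entropy of a ferromagnet is therefore strictly concave up to its first global maximum (Theorem~\ref{thmconcave}). In particular, no choice of ferromagnetic couplings can move the transitions of Ref.~\cite{touchette2008} to a finite positive temperature.

The absence of a latent heat in Ising ferromagnets was known under geometric assumptions. Following work on $\mathbb{Z}^d$~\cite{bodineau2006,ads2015}, Raoufi~\cite{raoufi2020} proved that the free energy is differentiable for invariant, summable couplings on amenable transitive graphs. Hutchcroft~\cite{hutchcroft2023} proved that the plus state, including its magnetization, is H\"older continuous on nonamenable unimodular transitive graphs, with an exponent depending on the graph. For the cubic lattice, a power-law bound on the influence of the boundary on the energy of a bond has recently been obtained~\cite{onearm2026}. For locally tree-like graphs, Basak and Dembo~\cite{basak2017} proved continuity of the energy in some cases and had to assume it in general. Theorem~\ref{thmholder} needs no symmetry, summability or sparseness. To our knowledge, even its qualitative form is new in this generality. It concerns the energy only, since the magnetization of a ferromagnet can jump~\cite{accn1988}.

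\section{Many-switch model}

Let $\Omega_N(u,\gamma)$ be the number of configurations with $|U/N-u|<\gamma$, and put
\begin{equation}
\overline s(u)=\lim_{\gamma\to0}\limsup_{N\to\infty}\frac{\ln\Omega_N(u,\gamma)}{N},\qquad
\underline s(u)=\lim_{\gamma\to0}\liminf_{N\to\infty}\frac{\ln\Omega_N(u,\gamma)}{N}.
\end{equation}
Both functions are upper semicontinuous. Where they agree, their common value is the entropy $s(u)$. The entropy of any system of spins $\frac12$, with any interaction, is thus an upper semicontinuous function from $[0,\infty)$ to $\{-\infty\}\cup[0,\ln2]$ with $s(0)\ge0$. We call such a function \emph{admissible}.

\begin{theorem}\label{thmall}
Every admissible function is the entropy of a sequence of models \eqref{eqU} with finite parameters, in which all $J_{ij}\ge0$ and only one field is negative.
\end{theorem}

The frozen block of Ref.~\cite{touchette2008} acts as a switch between two energies. We use a switch with many positions, which selects both the energy and the number of free spins. Encoding the position by a domain wall, and enforcing constraints by penalties, are standard devices~\cite{chancellor2019,cuevas2016}.

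\medskip
\pf Let $s$ be admissible and $L=\lfloor N^{1/3}\rfloor$. Divide $[0,L]$ into $L^2$ closed intervals of length $1/L$. In each interval where $s$ is not identically $-\infty$, choose a point that maximizes $s$. Add the point $0$, and label the points $u_0,\ldots,u_k$, with $k\le L^2$, so that $s(u_0)\le\cdots\le s(u_k)$. Set $N'=N-k-1$ and $d_j=\lfloor N's(u_j)/\ln2\rfloor$.

Describe $N-1$ of the spins by the variables $(1+\sigma)/2\in\{0,1\}$, named $\tau_1,\ldots,\tau_k$ and $\rho_1,\ldots,\rho_{N'}$. Define
\begin{align}
U&=Nu_0+N\sum_{j=1}^k(u_j-u_{j-1})\tau_j+M\Phi,\\
\Phi&=\sum_{j=1}^{k-1}\tau_{j+1}(1-\tau_j)+\sum_{j=1}^k\ \sum_{d_{j-1}<i\le d_j}\rho_i(1-\tau_j)+\sum_{i>d_k}\rho_i,
\end{align}
with $M$ so large that $U\ge N^2$ whenever $\Phi\neq0$. We have $\Phi=0$ exactly when, for some $j\in\{0,\ldots,k\}$, the first $j$ of the $\tau$'s equal 1, the others equal 0, and $\rho_i=0$ for $i>d_j$. For each $j$ this gives $2^{d_j}$ configurations of energy $Nu_j$.

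All the pair terms are ferromagnetic, but the fields have both signs. Use the last spin $\sigma_N$ to replace each term $b\sigma_i$ of $U$ having $b>0$ by $-b\sigma_i\sigma_N$, and add $M'(1+\sigma_N)$. Nothing changes when $\sigma_N=-1$, and for large $M'$ we have $U\ge N^2$ when $\sigma_N=+1$. The only negative parameter is now $H_N=-M'$.

For fixed $u$ and $\gamma$ and large $N$, the configurations with $U\ge N^2$ do not count, and
\begin{equation}
\tfrac12e^{N's(u)}\le\Omega_N(u,\gamma)\le(k+1)\exp\Big[N\sup_{|u'-u|<\gamma}s(u')\Big].
\end{equation}
The lower bound comes from the point chosen in the interval containing $u$. Since $k=o(N)$ and $s$ is upper semicontinuous, the entropy is $s$. \done

The penalties grow quickly with $N$, but large penalties are not needed just to obtain a latent heat. The extensive energy $-\sum_{i<N}\sigma_i(1+\sigma_N)+bN\sigma_N$, with $0<b<1$, also has one negative field. It gives
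\begin{equation}
\lim_{N\to\infty}N^{-1}\ln Z=\ln2+\max\{\ln\cosh2\beta-b\beta,\ b\beta\},
\end{equation}
which has a corner at the positive root of $\ln\cosh2\beta=2b\beta$.

\section{Ferromagnetic models}

Can the last negative field be removed? It cannot. Let $u_N(\beta)$ be the canonical average of $U/N$.

\begin{theorem}\label{thmholder}
For every ferromagnet with any number $N$ of spins, every $\beta>0$ and every $0<t\le1$,
\begin{equation}
0\le\beta\,\big[u_N(\beta)-u_N(\beta+t\beta)\big]\le1600\,t^{1/400}.
\label{eqmain}
\end{equation}
\end{theorem}

We have not tried to optimize the two numbers. The plan is to switch on a small auxiliary field $h$. In this field the energy varies with the temperature at a rate at most of order $h^{-2}$. The main task is to show that switching on the field changes the energy per spin by at most a power of $h$.

Infinite couplings follow from finite ones by a limit. The fields can be absorbed by adding a spin $\sigma_0$ with $J_{0i}=H_i$, which does not change the distribution of $U$. We therefore consider a zero-field model on a set $V$ of $n=N+1$ vertices. A \emph{bond} is a pair $e=xy$ of vertices. We write $K_e=\beta J_e$ and $\sigma_e=\sigma_x\sigma_y$, and we let $E$ be the set of all bonds in $V$. For $D\subset E$, let $X_D=\sum_{e\in D}K_e\sigma_e$.

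The auxiliary field is represented by a further vertex $g$, the \emph{ghost}. Let $\av{\cdot}_{\lambda,h}$ be the average on $V^+=V\cup\{g\}$ with couplings $\lambda K_e$ on $E$ and coupling $h$ between $g$ and each vertex of $V$. The middle member of Eq.~\eqref{eqmain} is
\begin{equation}
N^{-1}\big[\av{X_E}_{1+t,0}-\av{X_E}_{1,0}\big].
\end{equation}
Each $\av{\sigma_e}$ is non-decreasing in every coupling, by Griffiths' inequality or by Eq.~\eqref{eqcov} below. This gives the lower bound.

\subsection{Rigid bonds}

We first dispose of the bonds that are almost never broken.

\begin{lemma}\label{lement}
For $D\subset E$, the sum $\sum_{e\in D}K_e(1-\av{\sigma_e}_{1,0})$ is at most the Shannon entropy of $(\sigma_e)_{e\in D}$.
\end{lemma}

\pf Let $P(a)$ be the probability that $(\sigma_e)_{e\in D}=a$, and let $Y(a)=\sum_{e\in D}K_e(1-a_e)$. The configurations with $\sigma_e=1$ on $D$ form a group $\mathcal G$ under pointwise multiplication. If $\zeta$ is one configuration realizing $a$, the set of all of them is $\zeta\mathcal G$. Hence $P(a)e^{Y(a)}$ is proportional to
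\[
\sum_{\sigma\in\mathcal G}\exp\sum_{e\notin D}K_e\zeta_e\sigma_e.
\]
Expand the exponential. Each product of spins sums over $\mathcal G$ to $0$ or $|\mathcal G|$, so the expression is largest for $\zeta\equiv1$. Thus $P(a)e^{Y(a)}\le P(1,\ldots,1)\le1$. Averaging $Y\le-\ln P$ gives the claim. \done

Fix $0<q\le\frac12$. Let $F$ be the set of bonds for which $\sigma_e=-1$ has probability greater than $q$ at $(\lambda,h)=(1,0)$. Lemma~\ref{lement} with $D=F$ gives
\begin{equation}
2\sum_{e\in F}K_e\le n/q.
\label{eqsoft}
\end{equation}
The variables $\sigma_e$ on $E\setminus F$ are determined by those on a spanning forest of $E\setminus F$, and each has entropy at most $q\ln(e/q)$. Therefore
\begin{equation}
\av{X_{E\setminus F}}_{1+t,0}-\av{X_{E\setminus F}}_{1,0}\le nq\ln(e/q).
\label{eqrigid}
\end{equation}

\subsection{Random currents}

We recall the random-current expansion~\cite{ghs1970,aizenman1982}. In this subsection $K$ stands for any non-negative couplings on $V^+$. For $W\subset V^+$, let $Z_W=2^{-|W|}\sum_\sigma\exp\sum_{e\subset W}K_e\sigma_e$, and let $G_W(x,y)=\av{\sigma_x\sigma_y}_W\in[0,1]$ be the correlation in the model restricted to $W$. We drop the subscript when $W=V^+$, and shorten the subscript $V^+\setminus C$ to $\setminus C$.

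Let $m$ be a multigraph on $W$ with $m_e$ \emph{edges} on the bond $e$. Let $\partial m$ be its set of vertices of odd degree, and write $x\leftrightarrow y$ if $x$ and $y$ are connected in $m$. As a set, $xy$ means $\{x\}\triangle\{y\}$, which is empty if $x=y$. Expanding the exponentials gives
\[
Z_W\av{\sigma_A}_W=\sum_{\partial m=A}\prod_e\frac{K_e^{m_e}}{m_e!},\qquad\sigma_A=\prod_{x\in A}\sigma_x.
\]
Multiply two such sums, over $m_1$ and $m_2$, and group the terms by $m=m_1+m_2$. The number of sets of edges of $m$ whose odd vertices are $xy$ is $2^{c(m)}$ if $x\leftrightarrow y$, and zero otherwise. Here $c(m)$ is the number of edges, minus the number of vertices, plus the number of components. With the weight $w(m)=2^{c(m)}\prod_eK_e^{m_e}/m_e!$, we obtain
\begin{equation}
\sum_{\partial m=A\triangle xy,\ x\leftrightarrow y}w(m)=Z_W^2\av{\sigma_A}_W\,G_W(x,y).
\end{equation}
We need three consequences, in which vertices may coincide:
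\begin{align}
\sum_{\partial m=xy}w(m)&=Z_W^2\,G_W(x,y),\label{eqone}\\
\sum_{\partial m=yy',\ y\leftrightarrow z}w(m)&=Z_W^2\,G_W(y,z)G_W(y',z),\label{eqtwo}\\
\sum_{\partial m=xy\triangle zz',\ x\not\leftrightarrow y}w(m)&=Z_W^2\,\mathrm{Cov}_W(\sigma_x\sigma_y,\sigma_z\sigma_{z'}).\label{eqcov}
\end{align}
Every component has an even number of odd vertices. Hence in Eq.~\eqref{eqcov} one of $z,z'$ is connected to $x$ and the other to $y$. We also use the following facts.

(i) The weight $w$ factorizes over components. Adding an edge on an empty bond $e$ multiplies $w$ by $K_e$ if it joins two components, and by $2K_e$ otherwise. Adding two edges from $x$ to vertices $y,y'$ of one other component multiplies $w$ by $2K_{xy}K_{xy'}$ if $y\ne y'$, and by $K_{xy}^2$ if $y=y'$. Both cases are covered by summing $K_{xy}K_{xy'}$ over \emph{ordered} pairs. If the bonds are empty but $x$ is already connected to $y$ and $y'$, there is an extra factor 2.

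(ii) The probability proportional to $w$ on $\{\partial m=A\}$ is the law of $m_1+m_2$, with $m_1,m_2$ independent, $\partial m_1=A$ and $\partial m_2=\emptyset$. Given the parities of $m_1$ and $m_2$ on all bonds, the $m_e$ are independent. Call $e$ \emph{free} if both of its parities are even. Then $m_e>0$ with probability $\tanh^2K_e$ if $e$ is free, and with probability 1 otherwise. For $A=\emptyset$, the mean of $m_e$ is $2K_e\av{\sigma_e}\le2K_e$.

(iii) A connected multigraph with even degrees has no bridge, that is, no edge whose removal disconnects it. Any two of its vertices are therefore joined by two edge-disjoint simple paths.

\subsection{Changing the temperature}

\begin{lemma}\label{lemtemp}
For $\lambda,h>0$ and $zz'\in E$, we have $\lambda\,\partial_\lambda\av{\sigma_z\sigma_{z'}}_{\lambda,h}\le2/h^2$.
\end{lemma}

\pf The left side is $\sum_{e\in E}\lambda K_e\,\mathrm{Cov}(\sigma_e,\sigma_z\sigma_{z'})$. Use Eq.~\eqref{eqcov} and add an edge on $e$. By (i), the result is $G(z,z')\le1$ times the mean number of bridges in $E$ that separate $z$ from $z'$, under the law with $\partial m=zz'$.

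Condition on the parities, and fix a simple path from $z$ to $z'$ on which $m_1$ is odd. All the bridges in question lie on this path. Mark a vertex of the path if it is $g$ or is joined to $g$ by an edge. By (ii), vertices are marked independently, each with probability at least $\tanh^2h$. An edge in $E$ lying on the path between two marked vertices is not a bridge. The mean number of edges before the first marked vertex is at most $\sum_{j\ge1}(1-\tanh^2h)^j=1/\sinh^2h\le1/h^2$. The same holds from the other end. \done

With Eq.~\eqref{eqsoft}, this gives
\begin{equation}
\av{X_F}_{1+t,0}\le\av{X_F}_{1+t,h}\le\av{X_F}_{1,h}+\frac{nt}{qh^2}.
\label{eqtemp}
\end{equation}

\subsection{Changing the field}

From now on $\lambda=1$ and $0<h\le1$. Our aim is the bound
\begin{equation}
h\,\partial_h\av{X_F}_{1,h}\le4n\varepsilon/q,\qquad\varepsilon=h^{1/98}.
\label{eqfield}
\end{equation}

Let $a^A(C)$ be the total weight of the connected multigraphs with vertex set $C$ and $\partial m=A$. For $x\in C\subset V$ and a non-negative vector $\ell=(\ell_y)_{y\in V}$ with sum $|\ell|$, define
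\begin{gather}
\mu_x(C)=h\sum_{z\in C}a^{zx}(C)\frac{Z_{\setminus C}^2}{Z^2},\qquad
\nu(C)=h^2\sum_{z,z'\in C}a^{zz'}(C)\frac{Z_{\setminus C}^2}{Z^2},\\
\eta_C(\ell)=\sum_{y\in V\setminus C}\ell_y\,G_{\setminus C}(y,g)\le|\ell|,\\
\Delta_x(\ell)=\sum_{C\ni x}\mu_x(C)\,\eta_C(\ell),\qquad
Q_x(\ell)=\sum_{C\ni x}\nu(C)\,\eta_C(\ell)^2.
\end{gather}
The left side of Eq.~\eqref{eqfield} is $h\sum_{z\in V}\sum_{e\in F}K_e\,\mathrm{Cov}(\sigma_e,\sigma_z\sigma_g)$. Apply Eq.~\eqref{eqcov}, call $x$ the end of $e$ that is connected to $z$, and call $C$ its component. Summing over the multigraph outside $C$ with Eq.~\eqref{eqone} gives
\begin{equation}
h\,\partial_h\av{X_F}_{1,h}=\sum_{x\in V}\Delta_x(k^x),
\label{eqdecomp}
\end{equation}
where $k^x_y=K_{xy}$ if $xy\in F$ and $k^x_y=0$ otherwise. Conditioning on a component in this way is a classical technique~\cite{abf1987}.

The terms of $\Delta_x$ have a vertex of odd degree at $x$, so they are not probabilities under any one law. The key step removes this defect by two applications of the Cauchy--Schwarz inequality, one on each side of the bond.

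\begin{lemma}\label{lemcs}
$\Delta_x(\ell)^4\le|\ell|^2\,Q_x(\ell)$.
\end{lemma}

\pf Adding the edge $zg$ to a term of $\sum_C\mu_x(C)$ produces a multigraph with $\partial m=xg$ and absorbs the factor $h$. The map is injective, since $zg$ is then the only edge to $g$ from the component of $x$ within $V$. Hence $\sum_C\mu_x(C)\le G(x,g)\le1$, and
\begin{equation}
\Delta_x(\ell)^2\le\sum_{C\ni x}\mu_x(C)\,\eta_C(\ell)^2.
\label{eqcs1}
\end{equation}
By Eq.~\eqref{eqtwo}, split according to the component $B$ of $g$,
\begin{equation}
Z_{\setminus C}^2\,\eta_C(\ell)^2=\sum_{B\ni g,\ B\cap C=\emptyset}b(B)\,Z_{\setminus(B\cup C)}^2,\qquad
b(B)=\sum_{y,y'\in B\cap V}\ell_y\ell_{y'}a^{yy'}(B).
\label{eqB}
\end{equation}
Insert this in Eq.~\eqref{eqcs1} and sum over $C$ first, using Eq.~\eqref{eqone}. The right side of Eq.~\eqref{eqcs1} becomes $\sum_B\pi(B)\chi_B$, where $B$ contains $g$ but not $x$, and
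\[
\pi(B)=b(B)\frac{Z_{\setminus B}^2}{Z^2},\qquad\chi_B=h\sum_{z\notin B}G_{\setminus B}(z,x).
\]
Equation~\eqref{eqB} with $C=\emptyset$ shows that $\sum_B\pi(B)\le|\ell|^2$. Therefore $\Delta_x(\ell)^4\le|\ell|^2\sum_B\pi(B)\chi_B^2$. By Eq.~\eqref{eqtwo} again,
\[
Z_{\setminus B}^2\,\chi_B^2=\sum_{C\ni x,\ C\cap B=\emptyset}h^2\sum_{z,z'\in C}a^{zz'}(C)\,Z_{\setminus(B\cup C)}^2.
\]
Summing now over $B$ first, with Eq.~\eqref{eqB}, gives $\sum_B\pi(B)\chi_B^2=Q_x(\ell)$. \done

Below, probabilities and means $\E$ refer to the law $w/Z^2$ on the multigraphs on $V^+$ with $\partial m=\emptyset$. A \emph{cluster} is a component of $m$ restricted to $V$. A \emph{ghost edge} is an edge ending at $g$, and a cluster is \emph{anchored} if it has a ghost edge. Let $\Gamma$ be the total number of ghost edges. By (i), $\nu(C)$ is the probability that $C$ is a cluster with exactly two ghost edges. With (ii), we thus have
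\begin{equation}
\sum_{C\ni x}\nu(C)\le1,\qquad\E\,\Gamma\le2hn.
\label{eqnu}
\end{equation}

Let $\Lambda=\{x\in V:|k^x|\le1/\varepsilon\}$. By Eq.~\eqref{eqsoft}, at most $n\varepsilon/q$ vertices lie outside $\Lambda$. We claim that $\Delta_x(k^x)\le1$ for every $x$. Add the edges $xy$ and $zg$ to a term of $\Delta_x(k^x)$. By (i), $2\Delta_x(k^x)$ is the mean number of connected sets $C\subset V$ that contain $x$ and are left by exactly two edges, one a ghost edge and the other on a bond of $F$ at $x$. If such a set exists, fix two edge-disjoint simple paths from $x$ to $g$, by (iii). The edge on the bond of $F$ must be the first edge of one of them, and it determines $C$. So there are at most two such sets, which proves the claim. Hence
\begin{equation}
\sum_{x\notin\Lambda}\Delta_x(k^x)\le n\varepsilon/q.
\label{eqhub}
\end{equation}

Call a bond of $F$ with at least one end in $\Lambda$ \emph{strong} if $K_e>\varepsilon^{37}$, and \emph{weak} otherwise. Since $\Delta_x$ is linear, the two kinds can be treated separately.

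\subsection{Strong bonds}

Let $E_s$ be the set of strong bonds. Then $|E_s|\le n\varepsilon^{-38}$, and $K_e\le1/\varepsilon$ on $E_s$. Let $T_e$ be the probability that the ends of $e$ lie in two different anchored clusters. The next lemma adapts the argument of Aizenman, Kesten and Newman~\cite{akn1987}, in the ``two-ghost'' form applied to the Ising model by Hutchcroft~\cite{hutchcroft2023}, to a finite graph without symmetry.

\begin{lemma}\label{lemstrong}
$\sum_{e\in E_s}K_eT_e\le10\,n\varepsilon^7$.
\end{lemma}

\pf Condition on the parities and on all $m_e$ with $e\notin E_s$, including the ghost edges. For $e\in E_s$, put $\xi_e=K_e(\mathbf 1[m_e>0]/\tanh^2K_e-1)$ if $e$ is free, and $\xi_e=0$ otherwise. These variables are independent, with mean zero and variance at most $K_e^2/\sinh^2K_e\le1$. Moreover $\xi_e\ge-1/\varepsilon$, and $\xi_e=-K_e$ when $m_e=0$. For a cluster $C$, let $d(C)$ be the number of strong bonds touching it, and let $\xi(C)$ be the sum of $\xi_e$ over these bonds.

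Whether $e$ touches an anchored cluster does not depend on $m_e$. The sum of $\xi_e$ over the strong bonds that do so therefore has mean zero. The sum of $\xi(C)$ over anchored clusters differs from it only by counting twice the bonds between two different anchored clusters, and these bonds are empty. Hence
\begin{equation}
\sum_{e\in E_s}K_eT_e=-\E\sum_{C\ \text{anchored}}\xi(C).
\end{equation}

Let $r=\varepsilon^{-90}$. There are at most $\Gamma$ anchored clusters, so those with $d(C)<r$ contribute at most $2hnr/\varepsilon=2n\varepsilon^7$. Writing $C_x$ for the cluster of $x$, the others contribute at most
\begin{equation}
\sum_{e\in E_s}\sum_{x\in e}\E\Big[\frac{|\xi(C_x)|}{d(C_x)}\,\mathbf 1[d(C_x)\ge r]\Big].
\label{eqbig}
\end{equation}
Explore $C_x$ by revealing, one at a time, the strong bonds that touch the part already found. Let $M_k$ be the sum of the first $k$ revealed $\xi_e$, kept constant once the exploration ends. It is a martingale with $\E M_k^2\le k$, and $M_{d(C_x)}=\xi(C_x)$. Doob's inequality on the ranges $2^jr\le k<2^{j+1}r$ gives
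\[
\E\sup_{k\ge r}\frac{M_k^2}{k^2}\le\sum_{j\ge0}\frac{4\cdot2^{j+1}r}{(2^jr)^2}=\frac{16}{r}.
\]
So the sum \eqref{eqbig} is at most $8|E_s|/\sqrt r\le8n\varepsilon^7$. \done

Let $\mathbf 1_y$ be the unit vector at $y$. By Eq.~\eqref{eqtwo}, $Q_x(\mathbf 1_y)$ is the probability that $C_x$ has exactly two ghost edges and $y$ lies in another anchored cluster. Lemma~\ref{lemcs} thus gives $\Delta_x(\mathbf 1_y)\le T_{xy}^{1/4}$. By H\"older's inequality,
\begin{equation}
\sum_{x\in\Lambda}\ \sum_{y:\,xy\in E_s}K_{xy}\Delta_x(\mathbf 1_y)\le(n/\varepsilon)^{3/4}(20\,n\varepsilon^7)^{1/4}\le3n\varepsilon.
\label{eqstrong}
\end{equation}

\subsection{Weak bonds}

Weak bonds, which are typical of long-range models, can be too numerous for the preceding argument. We use instead the fact that two weak edges at the same vertex rarely lead into one small component. For $y,y'\in S\subset W\subset V^+$, let $p_W^{yy'}(S)=a^{yy'}(S)Z_{W\setminus S}^2/Z_W^2$.

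\begin{lemma}\label{lemsmall}
Let $r\ge1$, and let $\varphi_W(y,y')$ be the sum of $p_W^{yy'}(S)$ over the sets $S\ni y,y'$ with $|S|\le r$. Then $\sum_{y'}\varphi_W(y,y')^2\le4r$.
\end{lemma}

\pf Sample $m$ on $W$ with $\partial m=\emptyset$, and let $p(S)$ be the probability that $S$ is a component. Mark each vertex independently with probability $1-\theta=1/(2r)$, and let $Y$ be the union of the components containing a mark. Let $\hat G=G_{W\setminus Y}(y,y')$ if $y,y'\notin Y$, and $\hat G=0$ otherwise. For fixed marks and fixed $Y$, sum over the multigraph on $W\setminus Y$ with Eqs.~\eqref{eqone} and \eqref{eqtwo}. This shows that $\hat G$ and $\hat G^2$ have the respective means
\[
\sum_{S\ni y,y'}p_W^{yy'}(S)\,\theta^{|S|}\qquad\text{and}\qquad\sum_{S\ni y,y'}p(S)\,\theta^{|S|}.
\]
Since $\theta^{|S|}\ge\frac12$ for $|S|\le r$, the first mean is at least $\varphi_W(y,y')/2$. Its square is at most the second mean. Summing over $y'$,
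\[
\sum_{y'}\varphi_W(y,y')^2\le4\sum_{S\ni y}p(S)\,|S|\,\theta^{|S|}\le4\max_kk\theta^k\le8r/e\le4r.
\]
This is the claim. \done

For $x\in\Lambda$, let $\ell^x_y=K_{xy}$ if $xy$ is weak, and $\ell^x_y=0$ otherwise. Then $|\ell^x|\le1/\varepsilon$ and $\sum_y(\ell^x_y)^2\le\varepsilon^{36}$.

\begin{lemma}\label{lemweak}
$\sum_{x\in\Lambda}Q_x(\ell^x)\le30\,n\varepsilon^6$.
\end{lemma}

\pf Let $C\subset V$ and $x\in C\cap\Lambda$. Call $(C,x)$ a \emph{fork} with apex $x$ if $m$ restricted to $C$ is connected and exactly four edges leave $C$: two ghost edges, and two edges on weak bonds at $x$ whose outer ends are connected to $g$ outside $C$. By (i) and Eq.~\eqref{eqtwo}, this event has probability $2\nu(C)\eta_C(\ell^x)^2$. The sum in the lemma is thus half the mean number of forks. We count the forks in three steps.

\emph{Step 1: at most six forks have the same apex.} Take a fork $(C,x)$. The set $C$ with its two ghost edges is a connected multigraph with even degrees. So is the component of $g$ outside $C$, together with $x$ and the two weak edges. By (iii), we can fix four edge-disjoint simple paths from $x$ to $g$. For any fork with apex $x$, each of these paths uses exactly one of the four leaving edges. The two weak edges are therefore the first edges of two of the paths, and they determine the fork. This leaves at most $\binom42=6$ possibilities. We keep one fork for each apex.

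\emph{Step 2: the kept forks form few chains.} A cluster containing a fork has at least three ghost edges. In each such cluster, choose three of them and call their ends $v_1,v_2,v_3\in V$. The set of a fork has only two ghost edges, so it misses some $v_i$. Call the least such $i$ the type of the fork.

Let $(C,x)$ and $(C',x')$ be different kept forks of the same type $i$, with $C\cap C'\neq\emptyset$. Suppose that $x\in C'$ and $x'\in C$. As $x\ne x'$, no edge within $V$ could then leave $C\cup C'$. This set would be a whole cluster, although it misses $v_i$. We may therefore assume that $x\notin C'$. The connected set $C'$ meets $C$ and could leave it only through $x$, so $C'\subset C\setminus\{x\}$.

Nested forks have the same two ghost edges. Two forks of one type that lie inside a common fork therefore intersect, and so are nested. It follows that the kept forks of one type form chains whose largest sets are disjoint. There are at most $\Gamma/2$ chains. The differences between consecutive sets of the chains are disjoint, so at most $n/r$ of them have more than $r$ vertices. We take $r=\varepsilon^{-6}$. Let $\Pi$ be the number of pairs of forks with $C'\subset C\setminus\{x\}$ and $|C\setminus C'|\le r$. Summing over the three types, we have shown that
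\begin{equation}
\text{number of forks}\le6\,\big[3\Gamma/2+3n/r+\Pi\big].
\label{eqforks}
\end{equation}

\emph{Step 3: close pairs are rare.} Take a pair counted by $\Pi$, and put $S=C\setminus C'$. The outer ends $y,y'$ of the two weak edges leaving $C'$ lie in $S$, because $x'\ne x$. The set $S$ has no ghost edge. The only edges leaving it are these two and the two weak edges at $x$, so $m$ restricted to $S$ has odd vertices $yy'$. Each of its components contains $y$ or $y'$, since $C$ is connected. By parity it is therefore connected.

The multigraph thus consists of its parts on $C'$, on $S$ and outside $C$, joined by three pairs of edges. With $W=V^+\setminus C'$, rule (i) gives
\begin{equation}
\E\,\Pi\le2\sum_{x'\in\Lambda}\sum_{C'\ni x'}\nu(C')\sum_{y,y'\in V\setminus C'}\ell^{x'}_y\ell^{x'}_{y'}
\sum_{\substack{S\subset V\setminus C'\\ y,y'\in S,\ |S|\le r}}p_W^{yy'}(S)\sum_{x\in S\cap\Lambda}\eta_{C'\cup S}(\ell^x)^2.
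\end{equation}
The last sum is at most $r/\varepsilon^2=\varepsilon^{-8}$. By Lemma~\ref{lemsmall} and the Cauchy--Schwarz inequality in $y'$,
\[
\sum_{y,y'}\ell^{x'}_y\ell^{x'}_{y'}\,\varphi_W(y,y')\le\varepsilon^{-1}\cdot\varepsilon^{18}\cdot2\sqrt r=2\varepsilon^{14}.
\]
Equation~\eqref{eqnu} then gives $\E\,\Pi\le4n\varepsilon^6$. Half the mean of Eq.~\eqref{eqforks} is therefore at most $9hn+9n\varepsilon^6+12n\varepsilon^6\le30n\varepsilon^6$. \done

Lemmas~\ref{lemcs} and \ref{lemweak} and H\"older's inequality give
\begin{equation}
\sum_{x\in\Lambda}\Delta_x(\ell^x)\le n^{3/4}\big(\varepsilon^{-2}\cdot30\,n\varepsilon^6\big)^{1/4}\le3n\varepsilon.
\label{eqweak}
\end{equation}

\subsection{End of the proof}

By Eqs.~\eqref{eqhub}, \eqref{eqstrong} and \eqref{eqweak}, the sum in Eq.~\eqref{eqdecomp} is at most $(1/q+6)n\varepsilon\le4n\varepsilon/q$. This proves Eq.~\eqref{eqfield}. The set $F$ does not depend on $h$, so we may integrate:
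\[
\av{X_F}_{1,h}-\av{X_F}_{1,0}\le392\,nh^{1/98}/q.
\]
Adding Eqs.~\eqref{eqrigid} and \eqref{eqtemp}, we obtain
\begin{equation}
\frac{\av{X_E}_{1+t,0}-\av{X_E}_{1,0}}{n}\le q\ln\frac eq+\frac1q\Big(\frac t{h^2}+392\,h^{1/98}\Big).
\end{equation}
Choose $h=t^{98/197}$ and $q=\frac12t^{1/394}$. The right side becomes
\[
t^{1/394}\Big[786+\tfrac12\ln(2e)+\tfrac1{788}\ln(1/t)\Big]\le800\,t^{1/400},
\]
where we used $t^a\ln(1/t)\le1/(ea)$ with $a=\frac1{394}-\frac1{400}$. Since $n\le2N$, Theorem~\ref{thmholder} follows. \done

\section{Equivalent ensembles}

We now return to the entropy. Let $f_N(\beta)=-N^{-1}\ln\sum_\sigma e^{-\beta U}$, so that $f_N'=u_N$. For $\beta>0$ these functions are concave and lie between $-\ln2$ and $0$. Every sequence of models therefore has a subsequence along which they converge.

\begin{theorem}\label{thmconcave}
Consider a sequence of ferromagnets for which $f_N(\beta)\to f(\beta)$ for all $\beta>0$. Then $f$ is continuously differentiable on $(0,\infty)$. Let $u_*=\lim_{\beta\to0^+}f'(\beta)\in[0,\infty]$. For all finite $u\in[0,u_*]$ the entropy exists, and
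\begin{equation}
s(u)=\inf_{\beta>0}\{\beta u-f(\beta)\}.
\label{eqleg}
\end{equation}
It is strictly increasing and strictly concave on this interval. If $u_*<\infty$, then $\overline s(u)\le s(u_*)$ for all $u$.
\end{theorem}

\pf The canonical entropy per spin is $\beta u_N-f_N\le\ln2$, so $0\le\beta u_N\le\ln2$. By Theorem~\ref{thmholder}, the $u_N$ are equicontinuous on compact subsets of $(0,\infty)$. The Arzel\`a--Ascoli theorem shows that $f$ is continuously differentiable and that $u_N\to f'$. As $f'(\beta)\to0$ for $\beta\to\infty$, the function $f'$ takes every value in $(0,u_*)$.

The rest is the usual G\"artner--Ellis argument~\cite{touchette2009}. Call $s^*(u)$ the right side of Eq.~\eqref{eqleg}. The inequality $\Omega_N(u,\gamma)e^{-\beta N(u+\gamma)}\le e^{-Nf_N(\beta)}$ gives $\overline s\le s^*$ everywhere. Now let $u=f'(\beta)$ and $0<a<\beta$. The canonical probability that $\pm(U/N-u)\ge\gamma$ is at most
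\[
\exp N\big[f_N(\beta)-f_N(\beta\mp a)\mp au-a\gamma\big],
\]
which tends to zero if $a$ is small. Hence $\Omega_N(u,\gamma)e^{-\beta N(u-\gamma)}\ge\frac12e^{-Nf_N(\beta)}$ for large $N$, and $\underline s(u)\ge\beta u-f(\beta)\ge s^*(u)$. This proves Eq.~\eqref{eqleg} on $(0,u_*)$, and also at $u=0$ if $u_*=0$. The equality extends to the end points, because $\underline s$ is upper semicontinuous and $s^*$ is continuous on $[0,\infty)$.

Suppose that the concave function $s^*$ were affine on an open interval inside $(0,u_*)$, and take $u=f'(\beta)$ in that interval. The line $u'\mapsto\beta u'-f(\beta)$ lies above $s^*$ and touches it at $u$, so it would coincide with $s^*$ on the interval. The same $\beta$ would then attain the infimum for each $u'$ in the interval, and $f'(\beta)=u'$ for all of them, which is absurd. So $s$ is strictly concave. As $s^*$ is non-decreasing, $s$ is also strictly increasing. Finally, for $u\ge u_*$ the function $\beta u-f(\beta)$ is non-decreasing in $\beta$, so $\overline s(u)\le s^*(u)=-f(0^+)=s(u_*)$. \done

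If the entropy of a sequence of ferromagnets exists, we can apply the theorem along a subsequence. The entropy is therefore strictly concave up to its first global maximum, or everywhere if it has no maximum. Every energy in $(0,u_*)$ is a canonical equilibrium value, and the two ensembles are thermodynamically equivalent there. The consequences of this for equilibrium states are discussed in Refs.~\cite{ellis2000,touchette2015}.

The interval cannot be enlarged. In the two-block model of Ref.~\cite{touchette2008} one has $u_*=\frac12$, which is the point $u=-\frac12$ in the convention of that paper. Its ensembles become non-equivalent immediately beyond this point.

Theorem~\ref{thmholder} also removes the continuity assumption of Basak and Dembo~\cite{basak2017}. They consider uniformly sparse graphs converging locally to a random tree. They prove that the zero-field Ising measures converge locally to the symmetric mixture of the plus and minus states at every continuity point of a certain non-decreasing function $\mathbb U(\beta)$. At such points, $\mathbb U$ is the limit of $N^{-1}\sum\av{\sigma_i\sigma_j}$, summed over the edges of the graph. These points are dense, so Eq.~\eqref{eqmain} shows that $\mathbb U$ has no jump. The convergence thus holds for every $\beta>0$.

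\section{Outlook and open problems}

Theorem~\ref{thmall} identifies all the entropies that occur when the signs in Eq.~\eqref{eqU} are unrestricted. Theorem~\ref{thmconcave} shows that non-concavity below the first global maximum requires a negative sign. Four questions that we have not settled follow.

\emph{Problem 1}. What is the best exponent in Eq.~\eqref{eqmain}? If the specific heat of a ferromagnet diverges as $|\beta-\beta_c|^{-\alpha}$ at some $\beta_c>0$, our bound gives $\alpha\le399/400$. How large can $\alpha$ really be?

\emph{Problem 2}. Which strictly concave functions occur as the rising part of the entropy of a ferromagnet?

\emph{Problem 3}. Which entropies occur when the signs are unrestricted but $\sum|J_{ij}|+\sum|H_i|$ is at most of order $N$? The many-switch model does not meet this condition.

\emph{Problem 4}. Does Theorem~\ref{thmholder} have an analogue for ferromagnetic plane rotators, or for Ising ferromagnets in a transverse field? It has none for Potts models with three or more states, whose mean-field transition is of first order.

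\end{document}
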